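# Alexander theorem for contact submanifolds of the five-sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every closed contact 3-manifold in the standard contact $S^5$ is contact isotopic to a closed braid, that is, to a submanifold which projects onto the standard $S^3$ as a simple covering branched along a transversal link. It follows that every such submanifold can be made compatible with the trivial open book of $S^5$.

---

Every link in $\mathbb R^3$ can be isotoped to a closed braid (Alexander [1]), and for a transversal link the isotopy can be chosen transversal (Bennequin [2]). Orevkov and Shevchishin [15] determined when two braids give the same transversal link. These results turn transversal knot theory into a question about braid groups.

In the standard contact $S^5$, transversal links are replaced by contact 3-manifolds, and closed braids by submanifolds which project onto $S^3$ as branched coverings. Etnyre and Furukawa [6] used such braids to construct contact embeddings. We show that their construction produces all contact submanifolds. This is Bennequin's theorem in dimension five.

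**Theorem.** *Every closed contact 3-dimensional submanifold of the standard contact $S^5$ is contact isotopic to a simple contact braid. Each component of the branch link can be taken to be a standard transversal unknot.*

Braiding theorems without a contact structure are due to Viro and Kamada [12] for surfaces in $\mathbb R^4$, and to Kolay [13] for piecewise linear 3-manifolds in $\mathbb R^5$. Hilden, Lozano and Montesinos [10] showed that each closed oriented 3-manifold has some braided embedding. In [6] smooth braids are perturbed into contact ones, and in [4] contact embeddings are found in every formal class. None of these results controls the contact isotopy class, which by [3] is not determined by formal data. We know of no earlier braiding theorem that does so above dimension three. We do not prove the corresponding Markov theorem, and we do not treat higher dimensions; see the Appendix.

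We first fix the terminology. Let $\lambda=\sum r_j^2\,d\theta_j$ on $\mathbb C^m$. It defines the standard contact structure on $S^{2m-1}$, and we put $\alpha_0=\lambda|_{S^3}$. The map $(v,w)\mapsto (v/|v|,\,w/|v|)$ identifies the complement of the circle $\{v=0\}$ in $S^5\subset\mathbb C^2\times \mathbb C$ with $(S^3\times\mathbb C,\ \alpha_0+\lambda)$.

A 3-manifold $N$ in a contact 5-manifold is a *contact submanifold* if $\alpha\wedge d\alpha$ does not vanish on it, and this form orients $N$. A *contact isotopy* of $N$ is an isotopy through contact submanifolds; it extends to an ambient contact isotopy. We use Gray's theorem and the contact neighborhood and disc theorems as in [8, Ch. 2].

**Definition 1.** A closed contact submanifold $N\subset S^3\times\mathbb C$ is a *simple contact braid* if:

1. The projection $N\to S^3$ is an orientation-preserving local diffeomorphism outside a link $R\subset N$. It is injective on $R$, and near each point of $R$ it is $(s,\zeta)\mapsto(s,\zeta^2)$ in suitable coordinates on $\mathbb R\times\mathbb C$.
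2. The images of $N$ under $w\mapsto\varepsilon w$, $0<\varepsilon\le1$, are contact.

The image of $R$ is the *branch link*. It is transversal, because $\alpha\wedge d\alpha=\alpha_0\wedge d\lambda$ at the points of $R$.

Our proof follows the plan of [2] and [15]: confine the part of $N$ that goes the wrong way to small zones, remove the shadows from them, and move the zones across the axis. The new difficulty is that a zone can be moved to the axis only if its slices are Liouville discs. To obtain such slices we use Giroux's convex surfaces [9] with short leaves, an idea used by Honda and Huang [11]. Lemma 3 is a contact version of the compression theorem [16], proved with a Nash–Kuiper corrugation.

We work in the following model. Let $S^4=\{|v|^2+u^2=1\}\subset\mathbb C^2\times\mathbb R$ and
$$M=S^4\times\mathbb R,\qquad \alpha=\lambda(v)+u\,dz .$$
All the forms $\alpha+s\,du$ are contact. The diffeomorphism $(v,u,z)\mapsto(e^{z/2}v,e^zu)$ onto $(\mathbb C^2\times\mathbb R)\setminus 0$ pulls $\lambda+dt$ back to $e^z(\alpha+du)$. By Gray's theorem, applied $U(2)\times\mathbb R$-equivariantly, $M$ is contactomorphic to $S^5$ minus two points. The sphere $\{u=z=0\}$ goes to a $U(2)$-orbit, which we may take to be the standard $S^3$.

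We call the two lines $\{v=0\}\subset M$ the *axes*. On their complement $W$ put $y=v/|v|$ and $\eta=u/|v|^2$. Then, up to a positive factor,
$$W=S^3\times\mathbb R_z\times\mathbb R_\eta,\qquad\alpha=\alpha_0+\eta\,dz .$$
The half $\{u>0\}$ of $M$, including its axis, is the standard $(\mathbb C^2\times\mathbb R,\ \lambda+dz)$, with $\mathbb C^2$-coordinate $y/\sqrt\eta$ off the axis. The involution $\iota(y,z,\eta)=(y,-z,-\eta)$ preserves $\alpha$ and exchanges the axes.

For $N\subset W$ with a fixed positive volume form, define $J$ and $B$ by
$$J\,\mathrm{vol}=\alpha_0\wedge d\alpha_0,\qquad B(g)\,\mathrm{vol}=dz\wedge(g\,d\alpha_0+\alpha_0\wedge dg).$$
The contact condition reads
$$J+B(\eta)>0. \tag{1}$$
The operator $B$ is linear, and it differentiates only along the level sets of $z$.

**Definition 2.** The map $(y,z):N\to S^3\times\mathbb R$ is the *diagram* of $N$, and $\eta$ is the *height*. The level sets of $z$ on $N$ are the *slices*, oriented as boundaries of sublevel sets. A point is *good* if $J>0$ there, and *bad* otherwise.

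A point is *hidden from above* (*below*) if another point of $N$ has the same image in the diagram and a larger (smaller) height. These points form a set $A_+$ (resp. $A_-$). Both sets are closed when the diagram is an immersion.

**Lemma 1.** *Let $N\subset W$ be a closed contact submanifold such that $y:N\to S^3$ satisfies Definition 1(1). Then $N$ is contact isotopic in $S^5$ to a simple contact braid with the same branch link.*

*Proof.* Let $N_\varepsilon$ be the image of $N$ under $(z,\eta)\mapsto(\varepsilon z,\varepsilon\eta)$. It is contact for $0<\varepsilon\le1$, since $J+\varepsilon^2B(\eta)=(1-\varepsilon^2)J+\varepsilon^2(J+B(\eta))>0$.

Put $\lambda_t=\eta\,dz-\frac t2\,d(\eta z)$ for $0\le t\le 1$. For $\alpha_0+\lambda_t$, the 3-form on $N_\varepsilon\cong N$ is
$$\alpha_0\wedge d\alpha_0+\varepsilon^2\lambda_t\wedge d\alpha_0+\varepsilon^2\alpha_0\wedge d\eta\wedge dz. \tag{2}$$
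Away from $R$ the first term dominates. Near $R$ the three terms are respectively $\ge c|\zeta|^2$, $O(\varepsilon^2|\zeta|)$ and $\ge c\varepsilon^2$; the last bound holds because $N$ is contact along $R$. So (2) is positive for all $t$ and all small $\varepsilon$.

The map $\Theta_t(y,z,\eta)=(e^{it\eta z/2}y,z,\eta)$ pulls $\alpha_0+\lambda_t$ back to $\alpha_0+\lambda_0$. Hence $\Theta_1\Theta_t^{-1}(N_\varepsilon)$ is a contact isotopy from $\Theta_1(N_\varepsilon)$ to $N_\varepsilon$ for the form $\alpha_0+\lambda_1=\alpha_0+\lambda(w)$, where $w=(\eta+iz)/\sqrt2$. Finally, any two contact tubular neighborhoods of $S^3\subset S^5$ are contact isotopic near $S^3$. ∎

Two elementary operations will be used repeatedly.

*Change of floor.* Let $h(y,z)$ have compact support. Let $\psi_z^{-1}$ be the contact isotopy of $S^3$ generated by the Hamiltonian $-h(\cdot,z)$, and write $\psi_z^*\alpha_0=\rho_z\alpha_0$. Then
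$$(y,z,\eta)\mapsto\big(\psi_z(y),\,z,\,\rho_z(y)(\eta-h)\big)$$
is a contactomorphism of $W$, contact isotopic to the identity. It preserves $A_\pm$. The same formula with $h=0$ lifts any contactomorphism $\psi$ of $S^3$ independent of $z$, and these lifts also preserve good points.

*Pushing.* Let $\chi\ge0$ be supported in a part of $N$ where the diagram is an immersion and $dz\neq0$. Let $V$ be a vector field along $y$ transversal to the slices. Replace $y$ by the normalization of $y+\sigma(z)\chi V$, keeping $z$ and $\eta$. If $\sigma\to0$ uniformly while $\sigma'$ stays bounded, the new slices converge to the old ones in $C^\infty$, and
$$\tilde J=J+\sigma'\chi j+o(1),\qquad \tilde B(g)=B(g)+o(1). \tag{3}$$
Here $j$ is linear in $V$, and we choose $V$ so that $j>0$. The effects of several pushes add up. In particular, we can make $J$ as large as we like on a given slice, over the set $\{\chi>0\}$, by a contact isotopy: take $\sigma'$ large on that slice and $\sigma'\ge-\varepsilon$ everywhere.

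The next lemma says that the function $z$ on $N$ can be perturbed freely in the $C^0$-topology.

**Lemma 2.** *Let $N\to W$ be a contact immersion whose diagram is an immersion near a compact set $K$. There are $\varepsilon>0$ and a smooth family of contact vector fields $X_c$, defined near $K$ where $|z-c|<\varepsilon$, with the following properties.*

1. *Every function $\tilde z$ with $|\tilde z-z|<\varepsilon$ and $\tilde z=z$ outside $K$ is the $z$-coordinate of a contact immersion inducing the same contact structure on $N$. This immersion depends smoothly on $\tilde z$, is the given one where $\tilde z=z$, and tends to it uniformly as $\tilde z\to z$. Near $K$ its diagram is an immersion, injective on sets of a fixed small diameter.*
2. *A point $p$ near $K$ is good for the new immersion if and only if $d\tilde z(X_{\tilde z(p)})<1$ at $p$.*
3. *If $\eta\ge0$ (resp. $\le0$) near a closed set $A\subset K$, then the same holds, on a fixed neighborhood of $A$, for the new height and for the Hamiltonians of all $X_c$.*

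*Proof.* Extend $\eta$ to a function $h$ on an immersed tubular neighborhood of the diagram, constant along its fibers. On the hypersurface $\{\eta=h\}$ the form $\alpha$ equals $\alpha_0+h\,dz$. Let $Y_z$ be the contact vector field on $S^3$ with Hamiltonian $h(\cdot,z)$. The field $\partial_z-Y_z$ lies in $\ker\alpha$, and its flow preserves $\ker\alpha$. It is transversal to $N$ because $N$ is contact.

Let $\Phi(p,c)$ be the point with $z=c$ on the trajectory through $p$. Then $\Phi^*\alpha=\rho\,\alpha_N$, where $\alpha_N=\alpha|_N$ and $\rho>0$. Moreover $(y,z)\circ\Phi$ is a local diffeomorphism. The map $p\mapsto\Phi(p,\tilde z(p))$ therefore satisfies (1).

Put $U_c=(h\circ\Phi/\rho)(\cdot,c)$, and let $X_c$ be the contact vector field with $\alpha_N(X_c)=U_c$. Then (3) is clear. The form $\alpha_0$ pulls back to $\rho(\alpha_N-U_{\tilde z}\,d\tilde z)$. Using $\iota_{X_c}(\alpha_N\wedge d\alpha_N)=U_c\,d\alpha_N+\alpha_N\wedge dU_c$, we get
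$$\alpha_0\wedge d\alpha_0=\rho^2\big(1-d\tilde z(X_{\tilde z})\big)\,\alpha_N\wedge d\alpha_N .$$
This gives (2). ∎

**Lemma 3.** *Every closed contact submanifold $N^3\subset M$ is contact isotopic to one which lies in $W$ and whose diagram is an immersion.*

*Proof.* By general position $N\subset W$. Along $N$ the ambient contact hyperplane splits symplectically as $\xi_N\oplus\nu$. The normal bundle $\nu$ is trivial because $N$ lies in $S^5$, and hence $c_1(\xi_N)=0$. Write
$$\partial_\eta=a+\varphi,\qquad a\in\xi_N,\quad\varphi\in\nu.$$
Then $d\alpha(a,\cdot)=dz$ on $\xi_N$. We must remove the zeros of $\varphi$. Generically they form an oriented null-homologous link $C$, and $d\eta(a)=1$ on $C$. The following steps are carried out on each component of $N$.

*Step 1.* Let $e$ be the Euler number of $\xi_N$ over a Seifert surface of $C$, relative to $a|_C$. It does not depend on the surface, since $c_1(\xi_N)=0$. We arrange that $e=0$.

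Choose a generic nowhere zero section $n$ of $\nu$. Using the Seifert surface $\{\varphi\in\mathbb R_{\le0}\,n\}$, we see that $e$ counts the points where $\partial_\eta$ is a negative multiple of $n$. A positive multiple $E$ of $\partial_\eta$ extends to a section of the contact hyperplane bundle of $M$ which vanishes transversally on the axes. For a generic contact isotopy of $N$, the solutions of $E+rn=0$, $r\ge0$, form an oriented 1-manifold. Its boundary shows that $e$ changes by the algebraic number of crossings of $N$ with the axes.

A crossing of either sign can be produced. Indeed, any two transversal arcs in $M\setminus N$ are contact isotopic there. So we may bring an arc of an axis close to $N$, push it through $N$ once with the desired sign, and apply the inverse ambient isotopy to $N$. Thus we get $e=0$.

*Step 2.* If $C=\varnothing$ we are done. Otherwise take a connected Seifert surface $Z$ of $C$. Since $e=0$, the pair $(dz,d\eta)$, given near $C$, extends to a pair of covector fields along $Z$ which are independent on $\xi_N$.

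We use the relative holonomic approximation theorem [5, Ch. 3]. It states that a section of a jet bundle near a polyhedron of positive codimension can be $C^0$-approximated by a holonomic one near a $C^0$-small isotopic copy of the polyhedron, with no change near a subpolyhedron where it is already holonomic. We obtain an isotopic copy $Z'$ of $Z$ and functions $\tilde z,\tau$ near $Z'$ such that:

- $(\tilde z,\tau)=(z,\eta)$ near a fixed collar of $C$ in $Z$;
- $\tilde z$ is as $C^0$-close to $z$ as we like;
- $d\tilde z$ and $d\tau$ are independent on $\xi_N$.

Extend $\tilde z$ to $N$ by a cut-off and apply Lemma 2. The link $C$ does not change, and now $d\tau(a)\ne0$ near $Z'$. As $Z'$ is connected and contains $C$, we have $d\tau(a)>0$ there.

*Step 3.* Identify a neighborhood of $N$ with a neighborhood of $N\times 0$ in $(N\times\mathbb C,\ \alpha_N+\lambda)$, so that $\varphi$ is a function $N\to\mathbb C$. Let $0\le\chi\le1$ equal $1$ near $Z'$ and be supported where $d\tau(a)>0$.

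The class of $\varphi/|\varphi|$ in $H^1(N\setminus C)$ differs from the dual of $Z'$ by a class coming from $H^1(N)$. So there is a map $e^{i\vartheta}:N\to S^1$ which equals $\varphi/|\varphi|$ on the closure of $\{\chi<1\}$.

Let $b_0\approx2.405<\pi$ be the first zero of the Bessel function $J_0$. Then $\Gamma(t)=\int_0^te^{ib_0\cos s}\,ds$ is periodic. Consider the graph of
$$w=-\frac Lk\,\chi\,e^{i\vartheta}\,\Gamma(k\tau).$$
For fixed $L$ and $k\to\infty$, both $w$ and $dw\wedge d\bar w$ are $O(1/k)$. So the graphs of $tw$, $0\le t\le1$, are contact. The normal component of $\partial_\eta$ along the graph of $w$ is
$$\varphi+L\,\chi\, d\tau(a)\,e^{i(\vartheta+b_0\cos k\tau)}+O(1/k).$$
Where $\chi=1$, it is nonzero if $L$ is large. Where $\chi<1$, the first term is bounded away from zero and makes an angle at most $b_0<\pi$ with the second. So the normal component vanishes nowhere for large $k$. ∎

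Next we put the upper sheets above the level $\eta=0$ and the lower sheets below it. A sheet hidden from both sides must then lie on this level. At a quadruple point there are two such sheets, so we temporarily let them touch.

**Lemma 4.** *Suppose that the diagram of $N$ is an immersion. After a contact isotopy preserving this property, there is a function $g$ on $N$ such that:*

1. *$(y,z,\eta-tg)$ is contact for $0\le t\le1$, and is an embedding for $t<1$;*
2. *$\eta-g\le0$ near $A_+$ and $\eta-g\ge0$ near $A_-$.*

*Proof.* We may assume that the diagram is self-transversal. It then has finitely many quadruple points and no points of higher multiplicity. Let $q$ be a quadruple point. Denote the sheets through it by $S_1,\dots,S_4$ from top to bottom, and their heights by $\eta_1,\dots,\eta_4$.

Write $B(g)=bg-Xg$, where $b$ is a function and $X$ is a vector field tangent to the slices. Generically the field $X$ on $S_2$ is transversal at $q$ to the other three sheets. Choose coordinates $(t,x,z)$ on $S_2$, with $q=(0,0,z_q)$, such that $X=\partial_t$ and $S_2\cap S_3=\{t=0\}$. After rescaling $X$ and $B$ by a common positive factor, we may assume that the segment $\{0<t\le3,\ x=0,\ z=z_q\}$ meets no other sheet of the diagram.

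Let $G>0$ solve $B(G)=0$ with $G=\eta_2-\eta_3$ at $t=0$. Put $g_0=G\,\kappa_1(t)\kappa_2(x)$. Here $\kappa_2$ is a narrow cut-off near $x=0$. The function $\kappa_1$ rises from $0$ to $1$ just before $t=0$ and falls back to $0$ on $[1,2]$. Then $B(-g_0)=G\kappa_2\kappa_1'\ge0$ outside $\{1\le t\le2\}$.

Push $S_2$ near $\{1\le t\le2\}$, away from the other sheets, so that $J+B(\eta-g_0)>0$ on the slice $z=z_q$. Let $g$ be $g_0$ times a narrow cut-off near $z_q$. By linearity, (1) holds for all the heights $\eta-tg$.

On $S_2\cap S_3$ we have $\eta_2-g\ge\eta_3$, with equality near $q$. If the cut-offs are narrow enough, the support of $g$ meets $S_4$ only close to $q$, where $\eta_2-g>\eta_4$. Doing this at every quadruple point proves the first assertion.

It remains to find a function $h(y,z)$ with $\eta-g\le h$ near $A_+$ and $\eta-g\ge h$ near $A_-$; a change of floor then gives the second assertion. The conditions on $h$ are convex, so it suffices to satisfy them locally. Below, heights refer to $\eta-g$.

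At a double or triple point with distinct heights, let $h$ extend the height of the second sheet. Now suppose that two sheets $\{x_1=0\}$ and $\{x_2=0\}$, with heights $f_1,f_2$, tie at the point. We have $f_1\ge f_2$ along their intersection. Extend $f_i$ independently of $x_i$, and put
$$h=f_1+f_2-f_i\big|_{x_1=x_2=0}.$$
For $i=2$ this equals $f_1$ on the first sheet and is $\ge f_2$ on the second. For $i=1$ it equals $f_2$ on the second sheet and is $\le f_1$ on the first. At a triple point we take the version which agrees with the middle sheet. At a quadruple point the two versions coincide and agree with both middle sheets. ∎

**Definition 3.** An oriented disc $D$ in a contact 3-manifold is *positive* if some positive multiple $\beta$ of the contact form satisfies $d\beta>0$ on $D$ and $\beta>0$ on $\partial D$. It is *negative* if it becomes positive when its orientation is reversed.

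A *box* is a subset $Q\cong D^2\times I$ of $N\subset W$, with $z$ as the second coordinate, on which the diagram is an immersion and one of the following holds:

- all slices of $Q$ are positive discs, and $Q\cap A_+=\varnothing$;
- all slices of $Q$ are negative discs, and $Q\cap A_-=\varnothing$.

The involution $\iota$ exchanges the two kinds of boxes.

**Lemma 5.** *Let $\Sigma$ be a closed oriented surface in a contact 3-manifold, and let $\delta>0$. After a $C^0$-small isotopy, $\Sigma$ has an arbitrarily thin $t$-invariant neighborhood $\Sigma\times[-2,2]$ and contains disjoint compact graphs $G_\pm$ with the following property. For every $\varepsilon>0$ there is a function $f$ on $\Sigma$, with $|f|<1$ and $f=0$ on $G_+\cup G_-$, such that:*

1. *on each surface $\{t=f+c\}$, $|c|\le1$, every point not lying over $G_-$ (resp. $G_+$) is interior to a positive (resp. negative) disc of diameter $<\delta$;*
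2. *along $G_\pm\times[-1,1]$, the form $d(t-f)$ is $\varepsilon$-close to a positive multiple of $\pm\alpha$.*

*Proof.* Take a fine triangulation of $\Sigma$ whose faces lie in Darboux balls. By a $C^0$-small isotopy, make the vertices radial sources and the edges Legendrian. Stabilize the edges so that the contact planes twist negatively along them relative to $\Sigma$.

Use coordinates with $\alpha=dx_3-x_2\,dx_1$ around an edge $\{x_2=x_3=0\}$. We can then take $\Sigma$ to be $\{x_3\cos\vartheta(x_1)=x_2\sin\vartheta(x_1)\}$, where $\vartheta'>0$, and $\vartheta'<1$ at the zeros of $\sin\vartheta$. The singular points on the edge are alternately sources and sinks. So the 1-skeleton consists of leaves going from sources to sinks.

Such leaves survive small perturbations. By [9], a $C^\infty$-small perturbation makes the characteristic foliation Morse–Smale, and then $\Sigma$ is convex. Every leaf is confined to a closed face, so all leaves are short.

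There are no closed leaves. Also, the two stable separatrices of a positive saddle come from different sources, and likewise for negative saddles and sinks. Otherwise a face would contain a Legendrian unknot with $tb=0$, contrary to [2].

Let $G_+$ consist of the sources, the positive saddles and their stable separatrices. Define $G_-$ symmetrically. The backward leaf through a point $p\notin G_-$ tends to a source or to a positive saddle. A suitable small neighborhood of this source, or of the source–saddle–source arc in $G_+$, is a positive disc. Its image under the characteristic flow for a long time is a positive disc containing $p$. It is small because the leaves are short. Negative discs are obtained in the same way. This proves (1) for $f=0$.

Near $G_\pm$ the contact structure is $\ker(\pm dt+\beta)$, where $d\beta$ is an area form on $\Sigma$. The Liouville field of $\beta$ is tangent to the edges of $G_\pm$, vanishes at their ends, and takes infinite time to traverse them. Hence a compactly supported reparametrization of each open edge makes this field arbitrarily small along the whole edge.

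Extend these reparametrizations to a Hamiltonian diffeomorphism $\Xi$, using Hamiltonians which vanish on the edges and are supported in thin neighborhoods of compact subarcs. Then $\Xi^*\beta=\beta\pm df$, where $f$ vanishes on $G_\pm$ and is uniformly small if the neighborhoods are thin. The characteristic foliation of $\{t=f+c\}$ is the pull-back of the original one by $\Xi$, so (1) persists. Finally,
$$d(t-f)=\pm(\pm dt+\beta)\mp\Xi^*\beta ,$$
and $\Xi^*\beta$ is small along $G_\pm$. This gives (2). ∎

**Lemma 6.** *Let $N$ be as in the conclusion of Lemma 4. After a contact isotopy, the diagram is still an immersion and every bad point is interior to a box.*

*Proof.* Apply Lemma 2, with $K=N$, to the immersion $(y,z,\eta-g)$. There are open sets $O_\pm\supset A_\pm$ such that the new height and the Hamiltonians of the $X_c$ are $\le0$ on $O_+$ and $\ge0$ on $O_-$. Choose $\delta$ such that the $2\delta$-neighborhood of $A_\pm$ lies in $O_\pm$.

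Take closely spaced regular levels of $z$ and perturb them, by Lemma 5, to surfaces $\Sigma_i$ with disjoint invariant neighborhoods. Let $\tilde z$ be a staircase approximation of $z$. It is locally constant outside these neighborhoods and equals $\psi_i(t-f_i)$ inside the $i$-th one, where $\psi_i$ is nondecreasing and $\psi_i'=0$ outside $(-1,1)$. We fix the $\psi_i$ first. Then we choose the $f_i$ by Lemma 5 with $\varepsilon$ so small that Lemma 5(2) gives
$$d\tilde z(X_{\tilde z})<1\quad\text{at the points of } O_\pm\text{ lying over }G_\pm. \tag{4}$$
This is possible because at such points $\pm\alpha(X_c)\le0$.

Consider the immersions corresponding to $(1-t)z+t\tilde z$. Let $p_1\ne p_2$ have the same image in the diagram of one of them. If $\tilde z$ is close to $z$, this pair is close to a double point pair of $N$, say with $p_1$ on the upper sheet. Then $p_1\in O_-$ and $p_2\in O_+$, so the new height of $p_1$ is $\ge0$ and that of $p_2$ is $\le0$. The heights can be equal only near a pair on which $\eta-g$ ties, and there $g(p_1)>g(p_2)$.

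So adding a small positive multiple of $g$ to the height turns the whole family into a contact isotopy of embeddings. This changes neither the diagram nor the set of good points. For the final embedding, the hidden sets lie in the $\delta$-neighborhoods of the old ones.

Let $p$ be a bad point of the final embedding. By Lemma 2(2) it lies in one of the layers, on a slice $\{t=f_i+c\}$ with $\psi_i'(c)>0$. If $p\notin O_+$ and $p$ is not over $G_-$, it is interior to a positive disc of diameter $<\delta$. This disc is not hidden from above, so it thickens to a box. The same holds with the signs exchanged.

Since $G_+\cap G_-=\varnothing$, three cases remain: $p\in O_+\cap O_-$; $p\in O_+$ lies over $G_+$; or $p\in O_-$ lies over $G_-$. In the first case the $X_c$ vanish near $p$. In the other two, (4) applies. In each case $p$ is good, a contradiction. ∎

**Lemma 7.** *Let $N$ be as in the conclusion of Lemma 6. After a contact isotopy, all bad points lie in the interiors of finitely many boxes $Q$ whose intervals $z(Q)$ are disjoint.*

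*Proof.* Choose short boxes $Q_1,\dots,Q_m$ and functions $\chi_i\geq 0$ supported in their interiors, such that the interiors of the sets $\{\chi_i=1\}$ cover the bad points.

Let $Q_i$ be a positive box. Write $\alpha_0=k\beta$ on its slices, with $\beta$ as in Definition 3 and with Liouville field $Z$. For any function $\gamma$ we have, on the slices,
$$k\gamma\,d\alpha_0+\alpha_0\wedge d(k\gamma)=k^2(\gamma-Z\gamma)\,d\beta .$$
The field $Z$ points outwards along the boundary. Take $\gamma$ to be a cut-off decreasing along $Z$, times a cut-off in $z$. We get $g_i=k\gamma\ge0$ supported inside $Q_i$, with $B(g_i)\ge0$ everywhere and $B(g_i)>0$ on $\operatorname{supp}\chi_i$. For a negative box we get $g_i\le0$ with the same properties.

Adding $C\sum g_i$ to $\eta$ is a contact isotopy for any $C>0$. Indeed, we raise only points not hidden from above and lower only points not hidden from below.

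Now push $N$ by all the $\chi_i$, with the $j_i$ in (3) so large that $J+\sum\chi_ij_i>0$ on $N$. Use periodic functions $\sigma_i$ with $-4m\le\sigma_i'\le1$ and $\sigma_i'=1$ outside one open interval in each period. These intervals can be chosen with disjoint closures for different $i$.

Choose $C$ large first, and then the period small. By (3), condition (1) holds throughout the push. Every remaining bad point lies in some $\operatorname{supp}\chi_i$, over one of the intervals of $\sigma_i$. The parts of the $Q_i$ over the closures of these intervals are the required boxes. ∎

It remains to move the boxes across the axes.

**Lemma 8.** *Let $Q$ be a box whose boundary consists of good points. There is a contact isotopy in $M$, preserving $z$ and moving only the interior of $Q$, after which $Q$ lies in $W$ and has the following property. All its points are good except for finitely many circles, near which $y$ has the form $(s,\zeta)\mapsto(s,\zeta^2)$. These circles project injectively onto disjoint standard transversal unknots, which can be chosen to miss any given link in $S^3$.*

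*Proof.* Using $\iota$, we may assume that $Q=D\times I$ is positive. Choose a compact set $K\subset\operatorname{int}D$ such that the bad points of $Q$ lie in $\operatorname{int}K\times\operatorname{int}I$.

*Step 1. Charts.* For $c\in I$, the slice $D_c$ is an embedded positive disc in $S^3$, since it is not hidden from above. It has a neighborhood with contact form $d\theta+\beta$, where $\beta$ is as in Definition 3. Let $\gamma$ be positive inside $D_c$, vanish transversally on $\partial D_c$, and be nonincreasing along the Liouville field $Z$.

Consider the contact vector field with Hamiltonian $\gamma\, b(\theta)$, where $b$ is a bump function with $b(0)=1$. Its $\theta$-component is $b(\gamma-Z\gamma)$. So its flow embeds $\operatorname{int}D_c\times\mathbb R$ in $S^3$, with contact form $d\theta+\beta/\gamma$.

The Liouville plane $(\operatorname{int}D_c,\beta/\gamma)$ has a standard end. By Moser's method it is isomorphic to $(\mathbb C,\lambda+df)$ with $f$ compactly supported. We obtain a contact embedding of $(\mathbb R_\theta\times\mathbb C_x,\ d\theta+\lambda)$ in $S^3$ in which $\operatorname{int}D_c$ is the graph $\theta=f(x)$. Rescale it so that $|f|<1/2$. Choose $r$ such that $K$ and $\operatorname{supp}f$ lie over $|x|<r$.

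For $z$ near $c$, a part of $Q$ is then a graph $\theta=f(z,x)$ over $|x|\le4r$, with these properties:

- $|f|<1/2$, and $K\times\{z\}$ lies over $|x|<r$;
- the Liouville field $Z_f$ of $\lambda+d_xf$ satisfies $Z_f|x|^2>0$ for $r\le|x|\le4r$.

By compactness there are $z_0<c_1<z_1<\dots<c_l<z_l$ in $I$ such that all bad points of $Q$ have $z\in(z_0,z_l)$ and the chart of $c_i$ has these properties over $[z_{i-1},z_i]$. Pushing near the levels $z_i$, we make those levels good. This creates no bad points outside $K\times I$ and preserves the listed properties.

So it suffices to treat one interval $[z_0,z_1]\ni c$. By the contact disc theorem, and after conjugating by the lift of a contactomorphism of $S^3$, we may assume that for $|\theta|\le1$ and $|x|\le4r$ the chart is
$$y=(x,e^{i\theta})/\sqrt{1+|x|^2}.$$
Put $k=(1+|x|^2)\eta$. Condition (1) becomes
$$f_z+k-Z_fk>0, \tag{5}$$
and a point is good if and only if $f_z>0$.

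*Step 2. Making the box rotationally symmetric.* For $|x|\ge r$ we have $f_z>0$ and $f(c,x)=0$. Hence $f(z_0,x)<0<f(z_1,x)$ there.

Put $s=|x|^2$. Let $\ell(s)$ be nonincreasing with a single, simple, zero. Let it equal $3/4$ for $|x|\le r$, and a negative constant close to $0$ for $|x|\ge 3r/2$. Then $f(z_0,\cdot)<\ell$ and $-\ell<f(z_1,\cdot)$.

So there is a function $\tilde f$, with $|\tilde f|<1$, equal to $f$ outside a compact subset of $(z_0,z_1)\times\{|x|<3r\}$, and with the following properties. On a smaller box
$$P=[z_0',z_1']\times\{|x|\le2r\}$$
it depends only on $(z,s)$. It satisfies $\tilde f(z_0',\cdot)=\ell$ and $\tilde f(z_1',\cdot)=-\ell$. And $\tilde f_z>0$ outside a compact subset of $\operatorname{int}P$.

Add $C\gamma(s)b(z)$ to $k$. Here $\gamma$ is nonincreasing, equals $1$ for $|x|\le3r$ and vanishes near $|x|=4r$. The cut-off $b$ is supported in $(z_0,z_1)$ and equals $1$ except very near the ends. This is an isotopy, because $Q$ is not hidden from above, and it adds at least $C\gamma b$ to the left side of (5).

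Take $C$ large. Inside the region $\gamma b=1$, deform $f$ linearly to $\tilde f$, and deform $k$ by a bounded amount so that $k=C$ on $P$. Inequality (5) persists. The moving part stays higher than every point of $N$ outside the graph with the same $z$, so no self-intersections appear.

*Step 3. Crossing the axis.* In the chart $\{u>0\}=\mathbb C^2\times\mathbb R$, the piece $P$ now has the form
$$(z,x)\mapsto\Big(\frac{(x,\,F(z,s))}{\sqrt{k(z,s)}},\ z\Big), \tag{6}$$
with $k=C$ and $F=F_0=e^{i\tilde f}$. For an arbitrary complex function $F$ and $k>0$, the map (6) is an embedding if $k_s\le0$. It is contact if
$$j_F+k-sk_s>0,$$
where $j_F$ depends only on $F$. Indeed, $j_F$ is the density of the pull-back of $\lambda\wedge d\lambda$ under $(x,F)$, and on the slices $d\lambda$ pulls back to $d\lambda(x)$.

Let $F_1$ be any function equal to $F_0$ near $\partial P$. First add $C'\gamma(s)b(z)$ to $k$, with new cut-offs supported in $\operatorname{int}P$ such that $\gamma'\le0$ and $\gamma b=1$ on the support of $F_1-F_0$. Then deform $F_0$ linearly to $F_1$. For large $C'$ this is a contact isotopy. The part that moves in the second stage is so close to the axis that it misses $N\setminus P$. It therefore remains only to choose $F_1$.

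Let $\Pi$ be the rectangle of parameters $(z,s)$, and let $\mathbb D$ be the closed unit disc. Consider maps $\Psi:\Pi\to\mathbb D$ for which $(1-|\Psi|^2)/s$ is smooth and positive. They correspond to the functions $F$ with $F(z,0)\ne0$, by
$$\Psi=\frac F{\sqrt{s+|F|^2}},\qquad F=\Psi\sqrt{\frac s{1-|\Psi|^2}} .$$
For such $F$ the piece (6) misses the axis, and its projection to $S^3$ is
$$y=\Big(\frac{x}{|x|}\sqrt{1-|\Psi|^2},\ \Psi\Big).$$
For $s>0$ this is $\mathrm{id}_{S^1}\times\Psi$. At $s=0$ it is a local diffeomorphism whenever $\Psi$ is.

The map $\Psi_0=e^{i\tilde f}/\sqrt{1+s}$ is an immersion near the three sides of $\Pi$ other than $\{s=0\}$. The image of these sides is a path with both ends on $\partial\mathbb D$. It has exactly one self-intersection, at the zero of $\ell$.

Choose a point $p$ inside the loop of this path, and let $\tilde{\mathbb D}\to\mathbb D$ be the double covering branched at $p$. The path lifts to an embedded arc, which cuts $\tilde{\mathbb D}$ into two discs. The germ of $\Psi_0$ along the three sides lifts to an embedding into one of them. Extend this lift to a diffeomorphism of $\Pi$ onto that disc, and let $\Psi_1$ be its composition with the covering.

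Then $\Psi_1=\Psi_0$ near the three sides. The map $\Psi_1$ is a local diffeomorphism of constant sign except for a simple branch point over $p$. For the corresponding $F_1$, all points of $P$ are good except for one circle, near which $y$ is $(s,\zeta)\mapsto(s,\zeta^2)$.

This circle projects onto $\{y_2=p\}$, which is a standard transversal unknot. For almost every $p$ it misses a given link, including the circles produced by the other intervals. ∎

*Proof of Theorem.* Let $N\subset S^5$ be a closed contact submanifold. After a small perturbation it lies in $M$.

*Step 1.* By Lemma 3, move $N$ into $W$ so that its diagram is an immersion.

*Step 2.* By Lemmas 4 and 6, arrange that every bad point is interior to a box.

*Step 3.* By Lemma 7, confine the bad points to the interiors of finitely many boxes lying over disjoint intervals of $z$. The boundaries of these boxes are good.

*Step 4.* Apply Lemma 8 to the boxes in turn, each time avoiding the branch circles already created. The isotopies preserve $z$, so they do not affect the remaining boxes.

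Now $y:N\to S^3$ satisfies Definition 1(1), and its branch link consists of standard transversal unknots. Lemma 1 completes the proof. ∎

**Example.** Let $f:S^3\to\mathbb C$ vanish transversally on a transversal link $L$ and induce its contact orientation. By the estimate for (2), the submanifold $\{w^2=\varepsilon^2f(y)\}$ is a simple contact braid of degree two for small $\varepsilon$; compare [6]. Its branch link is $L$, which may be arbitrarily knotted. By the Theorem, it is contact isotopic to a braid, in general of larger degree, whose branch link has only unknotted components.

## Appendix. Contact submanifolds from the point of view of open books

The *trivial open book* of $S^5$ has binding $\{v_1=0\}$. Its pages are the 4-balls on which $\theta=\arg v_1$ is constant. Call a contact submanifold $N$ *spun* if it is transversal to the binding and the pages, and the restriction of $\lambda$ is adapted to the induced open book of $N$. This means that $\lambda>0$ on the binding of $N$ and $d\lambda>0$ on its pages. Embeddings of this kind were used to construct examples in [14] and [7].

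**Proposition A.** *Every closed contact 3-dimensional submanifold of $S^5$ is contact isotopic to a spun one. In particular, it has a supporting open book whose pages are symplectic surfaces in the pages of the trivial open book.*

*Proof.* By the Theorem we may assume that $N$ is a simple contact braid. A contactomorphism $\psi$ of $S^3$ with $\psi^*\alpha_0=\rho\alpha_0$ lifts to the contactomorphism $(y,w)\mapsto(\psi(y),\sqrt\rho\,w)$. So by Bennequin's theorem [2] we may assume that the branch link misses $\{y_1=0\}$ and that $d\theta>0$ on it.

Near the circle $\{y_1=0\}$, the braid $N$ is locally a union of graphs $w=w_i(y)$. Deform them, keeping them disjoint, so that they depend only on $\arg y_2$ near this circle. By the estimate for (2), this is a contact isotopy after the rescaling $w\mapsto\varepsilon w$.

The standard form of $S^5$ is $\alpha=(\alpha_0+\lambda)/(1+|w|^2)$. Consider it on the rescaled braid. Near the binding, $(1+|w|^2)\,d\theta\wedge d\alpha=d\theta\wedge d\alpha_0>0$, and $\alpha>0$ on the binding itself. Near $R$,
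$$(1+|w|^2)\,d\theta\wedge d\alpha=d\theta\wedge d\alpha_0+\varepsilon^2\,d\theta\wedge d\lambda+O(\varepsilon^2|\zeta|)+O(\varepsilon^4).$$
The first term is $\ge c|\zeta|^2$. The second is $\ge c\varepsilon^2$, because at the points of $R$ the form $d\theta$ is a positive multiple of $\alpha_0$ on $N$. On the rest of $N$ the term $d\theta\wedge d\alpha_0$ dominates. So $d\theta\wedge d\alpha>0$ for small $\varepsilon$. ∎

In this position $N$ carries simple algebraic data. Let $d$ be its degree, and let the branch link be the closure of $b\in B_k$. The braid monodromy of $N$ takes the $k$ meridians in a page of $S^3$ to positive half-twists $\tau_1,\dots,\tau_k\in B_d$. The tuple $(\tau_1,\dots,\tau_k)$ is fixed by the Hurwitz action of $b$. The binding of $N$ is the closure of the quasipositive braid $\tau_1\cdots\tau_k$.

Two problems remain open.

**P1.** *Find a set of moves on the data $(b;\tau_1,\dots,\tau_k)$ that generates contact isotopy.* This would be the five-dimensional form of the theorem of [15].

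**P2.** *Does the Theorem hold for contact submanifolds of codimension two in $S^{2n+1}$ for $n\ge3$?* The most serious use of the dimension above is in Lemma 4, which needs the quadruple points of the diagram to be isolated.
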